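\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mix}{mix}

\begin{document}

\title[Sharp macroscopic bounds on areas of hypersurfaces]{Asymptotically sharp macroscopic bounds on areas of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that unit balls in the universal cover of a closed Riemannian $n$--manifold have volume at most $V_0$. We show that the simplicial norm of the class of a closed oriented hypersurface is at most $\const(n) \cdot (\log(1+V_0))^{n-1}$ times its area. The exponent is optimal, and the fundamental group is arbitrary. For hypersurfaces that map onto a hyperbolic manifold, we find the optimal constant as the radius of the balls goes to infinity, together with the optimal order of the error. As a consequence, Guth's conjecture on volumes of balls of radius $R$ holds up to a factor of $1 - \const(n) \cdot (\log R)/R$ in the total volume.
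\end{abstract}

\maketitle

\section{Introduction}

We prove the following inequality between the area of a hypersurface and the complexity of its homology class.

\begin{theorem}\label{main-thm}
Let $M$ be a closed connected Riemannian manifold of dimension $n \geq 3$, and suppose that no ball of radius $1$ in the universal cover $\widetilde{M}$ has volume greater than $V_0$. Let $i \co \Sigma \rightarrow M$ be a closed oriented immersed hypersurface. Then
\[\Vert i_*[\Sigma] \Vert_{\Delta} \leq \const(n) \cdot \bigl(\log(1 + V_0)\bigr)^{n-1} \cdot \Area \Sigma.\]
If $V_0$ is less than a positive constant depending only on $n$, then $\Vert i_*[\Sigma]\Vert_{\Delta} = 0$.
\end{theorem}

Here $\Vert \cdot \Vert_{\Delta}$ is Gromov's \textbf{\textit{simplicial norm}}~\cite{Gromov82}, the semi-norm on real homology induced by the $\ell^1$ norm on singular chains. We write $V_R(X)$ for the supremal volume of a ball of radius $R$ in $X$. In the language of~\cite{Guth10'}, an upper bound on $V_R(\widetilde{M})$ is a lower bound on macroscopic scalar curvature at scale $R$.

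Theorem~\ref{main-thm} strengthens the main theorem of Alpert's paper~\cite{Alpert17}, which builds on her work with Funano~\cite{AlpertFunano}. That theorem has an unspecified constant $\const(n, V_0)$, and it requires $\pi_1(M)$ to be residually finite and $\Sigma$ to be embedded and $2$--sided. More is known about the simplicial volume of $M$ itself. Guth bounded it by $\const(n, V_0) \cdot \Vol M$ for manifolds of hyperbolic type~\cite{Guth11}, Braun and Sauer extended the bound to all fundamental groups~\cite{BraunSauer}, and Alpert found explicit constants~\cite{Alpert22}. Recently Zhang~\cite{Zhang26}, addressing a question from~\cite{Alpert24}, proved the bound $\const(n) \cdot (\log(e + V_0))^n \cdot \Vol M$ when the systole of $M$ is greater than $2$; by taking finite covers this extends to residually finite groups. Theorem~\ref{main-thm}, applied to $M \times S^1$, gives Zhang's bound for all fundamental groups. The vanishing statement is related to the results of~\cite{Gil25} on hypersurfaces of small Urysohn width.

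The constants in those bounds are not sharp. The main feature of our method is that it gives the sharp leading constant when we compare $\Sigma$ to a hyperbolic manifold.

\begin{theorem}\label{sharp-thm}
Let $M$ and $\Sigma$ be as in Theorem~\ref{main-thm}, let $N$ be a closed connected oriented hyperbolic manifold of dimension $n-1$, and let $f \co M \rightarrow N$ be continuous. If $V_1(\widetilde{M}) \leq V_0$ and $V_0 \geq \const(n)$, then
\[\vert \deg (f \circ i) \vert \cdot \Vol N \leq \left(\frac{\log V_0 + \const(n) \cdot \log\log V_0}{n-2}\right)^{n-1} \cdot \Area \Sigma.\]
If instead we assume $V_R(\widetilde{M}) \leq V_R(\mathbb{H}^{n-1} \times \mathbb{R})$ for some $R \geq 2$, then
\[\Area \Sigma \geq \left(1 - \const(n) \cdot \frac{\log R}{R}\right) \cdot \vert \deg (f \circ i) \vert \cdot \Vol N.\]
\end{theorem}

The model case is $M = N \times S^1$ with an arbitrary metric, and $\Sigma$ homologous to $N$. If the ordinary scalar curvature of $M$ is at least that of $\mathbb{H}^{n-1} \times \mathbb{R}$, then $\Area \Sigma \geq \Vol N$ for $n = 3$~\cite{Shen97, Nunes13} and for $n = 4$~\cite{ChenJin}. Macroscopically this exact inequality is false: Proposition~\ref{error-prop} shows that an error of order $(\log R)/R$ does occur.

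Theorem~\ref{sharp-thm} also has a consequence in codimension $0$.

\begin{theorem}\label{guth-thm}
Let $(N, \mathrm{hyp})$ be a closed hyperbolic manifold of dimension $k \geq 2$, let $g$ be another Riemannian metric on $N$, and let $R \geq 2$. If
\[\Vol(N, g) < \left(1 - \const(k) \cdot \frac{\log R}{R}\right) \cdot \Vol(N, \mathrm{hyp}),\]
then $V_R(\widetilde{N}, \widetilde{g}) > V_R(\mathbb{H}^k)$.
\end{theorem}

Guth conjectures that $\Vol(N, g) < \Vol(N, \mathrm{hyp})$ is enough for all $R$~\cite[Conjecture 2]{Guth11}. Chodosh and Vikman have proved this for $k = 2$~\cite{ChodoshVikman}; we do not prove it for $k \geq 3$. The theorem of Besson, Courtois, and Gallot~\cite{BCG95} gives the conclusion for $R$ beyond a threshold that depends on $N$ and $g$. Following~\cite{Karam15, BalacheffKaram, Sabourau22, Alpert24}, Zhang~\cite{Zhang26} obtained the comparison for all $R \geq 1$ when the ratio of the two volumes is less than a small dimensional constant. Theorem~\ref{guth-thm} allows any ratio less than $1$, with a threshold for $R$ that depends only on that ratio and on $k$.

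In Section~\ref{section-stability} we prove Lemma~\ref{stability-lemma}, a macroscopic stability inequality that holds directly in the universal cover. In Section~\ref{section-main} we state Theorem~\ref{volume-thm}, an estimate for a manifold with bounded volumes of balls, and deduce the three theorems above. Section~\ref{section-thin} contains the proof of Theorem~\ref{volume-thm}. Its main step, Lemma~\ref{collapse-lemma}, says that we may ignore the part of the manifold where balls have very small volume, at a price proportional to the volume of a thin layer around that part. Section~\ref{section-examples} gives the examples that show sharpness.

\section{Stability lemma in the universal cover}\label{section-stability}

Guth's stability lemma~\cite{Guth10} and its $\mathbb{Z}$--coefficient version~\cite{Alpert17} compare an almost-minimizing hypersurface to the result of a surgery inside one ball. Such a surgery is only available when the ball contains no short loop crossing the hypersurface, which is one reason that~\cite{Alpert17} passes to a finite cover. We minimize among closed $1$--forms instead. This problem is convex, so we can perform all translates of a surgery in $\widetilde{M}$ simultaneously, each with a small weight, even though they overlap.

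\begin{lemma}[Macroscopic stability inequality in the universal cover]\label{stability-lemma}
Let $M$ be a closed connected oriented Riemannian manifold with $V_R(\widetilde{M}) \leq V$, and let $0 < r < R$. For every closed oriented immersed hypersurface $\Sigma$ and every $\delta > 0$, there is a closed oriented embedded hypersurface $\Sigma'$ in the same real homology class, with $\Area \Sigma' \leq \Area \Sigma + \delta$, such that every connected component $W$ of the preimage of $\Sigma'$ in $\widetilde{M}$ satisfies
\[\Area\bigl(W \cap B(x, r)\bigr) \leq \frac{2V}{R - r} \qquad \text{for all } x \in \widetilde{M}.\]
\end{lemma}

\begin{proof}
Let $I$ be the infimum of $\int_M \vert \beta \vert$ over smooth closed $1$--forms $\beta$ Poincar\'e dual to $\Sigma$. We have $I \leq \Area \Sigma$, because we can take a bump form in the normal direction on $\Sigma \times (-\tau, \tau)$, push it forward by the normal exponential map, and let $\tau \rightarrow 0$. Select $\beta$ with $\int_M \vert \beta \vert \leq I + \delta'$, where $\delta'$ is to be chosen small. The periods of $\beta$ are integers, so $\beta = du$ for a map $u \co M \rightarrow \mathbb{R}/\mathbb{Z}$. Let $\widetilde{u} \co \widetilde{M} \rightarrow \mathbb{R}$ be a lift. Each deck transformation changes $\widetilde{u}$ by an integer constant.

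Put $s = (R-r)/4$ and $a = V/(R-r)$. Fix $x \in \widetilde{M}$, and let $J$ be the bounded set of $t \in \mathbb{R}$ for which $\widetilde{u}^{-1}(t) \cap B(x, r+s)$ has area greater than $2a$. We claim that its measure $\vert J \vert$ is small. Let $\psi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $B(x, r+s)$ and supported in $B(x, R)$, with $\vert d\psi \vert \leq 1/(3s)$. Then $\int \vert d\psi \vert \leq \frac{4}{3}a$. Let $m$ be the greatest number of translates of the closed ball $B(x,R)$ that share a point. Let $h(t) = \vert J \cap (-\infty, t] \vert$, and define
\[\beta' = \beta - \frac{1}{m} \sum_{\gamma \in \pi_1(M)} \gamma^* d\bigl(\psi \cdot h(\widetilde{u})\bigr).\]
This form differs from $\beta$ by the differential of a Lipschitz function on $M$, so by approximation we have $\int_M \vert \beta' \vert \geq I$. Almost everywhere we have
\[\beta' = \Bigl(1 - \frac{1}{m}\sum_{\gamma} \gamma^*\bigl(\psi \cdot 1_J(\widetilde{u})\bigr)\Bigr)\beta - \frac{1}{m}\sum_{\gamma} \gamma^*\bigl(h(\widetilde{u})\, d\psi\bigr),\]
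and the coefficient of $\beta$ is nonnegative. Since $0 \leq h \leq \vert J \vert$, the coarea formula gives
\[I \leq I + \delta' - \frac{1}{m}\int_{\widetilde{M}} \psi \cdot 1_J(\widetilde{u}) \cdot \vert d\widetilde{u} \vert + \frac{\vert J \vert}{m}\int_{\widetilde{M}} \vert d\psi \vert \leq I + \delta' - \frac{2a \vert J \vert}{3m}.\]
Thus $\vert J \vert \leq 3m\delta'/(2a)$.

Apply this estimate at finitely many points $x$ whose translates come within distance $s$ of every point of $\widetilde{M}$. The images of the resulting sets $J$ in $\mathbb{R}/\mathbb{Z}$ have total measure at most $K\delta'$, where $K$ does not depend on $\delta'$. By the coarea formula there is a regular value $t$ of $u$ outside these images such that $\Sigma' = u^{-1}(t)$ has area at most $(I + \delta')/(1 - K\delta')$. For small $\delta'$ this is at most $\Area \Sigma + \delta$. The hypersurface $\Sigma'$, suitably oriented, is Poincar\'e dual to $\beta$. Each component of its preimage lies in a level set of $\widetilde{u}$ over $t$, these level sets are permuted by the deck group, and every ball of radius $r$ lies in a translate of one of the chosen balls $B(x, r+s)$. This proves the bound.
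\end{proof}

\section{Forms on the simplex and the main theorems}\label{section-main}

We treat the simplicial norm and the hyperbolic volume together, by expressing both as integrals of differential forms on a space of probability measures. This is the point of view of Gromov's smoothing technique~\cite{Gromov82, BalacheffKaram} and of the spherical volume of~\cite{BCG95}.

Let $\Gamma$ be a countable group, and let $\Delta(\Gamma)$ be the set of finitely supported probability measures on $\Gamma$, viewed as a simplex with vertex set $\Gamma$. A \textbf{\textit{form}} on $\Delta(\Gamma)$ is a compatible choice of a smooth differential form on each closed finite-dimensional face. For $\mu \in \Delta(\Gamma)$ and a tangent vector $u$ with support contained in that of $\mu$, we use the Fisher norm
\[\vert u \vert_{\mu}^2 = \sum_{\mu(\gamma) > 0} \frac{u(\gamma)^2}{\mu(\gamma)}.\]
By Cauchy--Schwarz we have $\Vert u \Vert_1 \leq \vert u \vert_{\mu}$. A $k$--form $\omega$ has \textbf{\textit{size}} at most $A$ if $\vert \omega_{\mu}(u_1, \ldots, u_k) \vert \leq A \prod_j \vert u_j \vert_{\mu}$ for all such $\mu$ and $u_1, \ldots, u_k$.

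Let $\Sigma$ be a closed oriented Riemannian $k$--manifold, and let $\widehat{\Sigma} \rightarrow \Sigma$ be a \textbf{\textit{$\Gamma$--cover}}, meaning a covering with an action of $\Gamma$ by deck transformations that is free and transitive on each fiber. Neither space needs to be connected. Distances in $\widehat{\Sigma}$ are measured along paths, and are infinite between components. We regard invariant functions, forms, and subsets of $\widehat{\Sigma}$ as living on $\Sigma$.

We call a map $G \co \widehat{\Sigma} \rightarrow \Delta(\Gamma)$ \textbf{\textit{tame}} if near each point it is a Lipschitz map into a finite-dimensional face. Wherever $G$ is differentiable, a coordinate of $G$ that vanishes also has vanishing derivative. So almost everywhere we may define a quadratic form and a Jacobian by
\[Q_G(e) = \vert dG_x(e) \vert_{G(x)}^2, \qquad \Jac G = \sqrt{\det Q_G}.\]
If $\omega$ has size at most $A$, then evaluating on an orthonormal basis that diagonalizes $Q_G$ gives $\vert G^*\omega \vert \leq A \cdot \Jac G$.

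For a Lipschitz function $\theta$ with values in $[0,1]$, we interpolate between two tame maps by
\[\mix_{\theta}(G, G') = \sin^2(\pi\theta/2) \cdot G + \cos^2(\pi\theta/2) \cdot G'.\]
The expression $\sum_{\gamma} dG(\gamma)^2/G(\gamma)$ is subadditive on maps to nonnegative measures, by Cauchy--Schwarz, and on a multiple $\sigma^2 G$ of a tame map it equals $4\, d\sigma^2 + \sigma^2 Q_G$, where $d\sigma^2$ means $(d\sigma)^2$. Therefore
\begin{equation}\label{mix-eq}
Q_{\mix_{\theta}(G, G')} \leq \pi^2 d\theta^2 + \sin^2(\pi\theta/2) \cdot Q_G + \cos^2(\pi\theta/2) \cdot Q_{G'}.
\end{equation}
If $\omega$ is closed, then in the sense of distributions we have the homotopy formula
\begin{equation}\label{homotopy-eq}
G^*\omega - G'^*\omega = d\beta,
\end{equation}
where $\beta$ is obtained by pulling $\omega$ back along $(x, s) \mapsto \mix_s(G(x), G'(x))$ and integrating over $s \in [0, 1]$. (The formula for Lipschitz maps follows from the smooth one by mollifying.) Thus for a closed invariant $k$--form $\omega$, the number
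\[\langle \omega, \Sigma \rangle = \int_{\Sigma} G^*\omega\]
is the same for all equivariant tame maps $G$. One such map is obtained by triangulating $\Sigma$, sending the vertices of $\widehat{\Sigma}$ equivariantly to $\Gamma$, and extending linearly.

The following theorem is proved in Section~\ref{section-thin}.

\begin{theorem}\label{volume-thm}
For each $k \geq 2$ there is $\varepsilon(k) > 0$ such that the following holds. Let $\widehat{\Sigma}$ be a $\Gamma$--cover of a closed oriented Riemannian $k$--manifold $\Sigma$, with $V_1(\widehat{\Sigma}) \leq V$, and let $\omega$ be a closed invariant $k$--form on $\Delta(\Gamma)$ of size at most $A$. If $V < \varepsilon(k)$, then $\langle \omega, \Sigma \rangle = 0$. If $V \geq \const(k)$, then
\[\vert \langle \omega, \Sigma \rangle \vert \leq A \cdot k^{-k/2} \cdot \bigl(\log V + \const(k) \cdot \log\log V\bigr)^k \cdot \Vol \Sigma.\]
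\end{theorem}

The forms that we need come from~\cite{Gromov82} and~\cite{BCG95}. We include the estimates of their sizes in our normalization.

\begin{lemma}\label{forms-lemma}
Let $M$ be a closed connected manifold of dimension $k + 1 \geq 3$, let $\Gamma = \pi_1(M)$, and let $i \co \Sigma \hookrightarrow M$ be a closed oriented embedded hypersurface, with preimage $\widehat{\Sigma}$ in $\widetilde{M}$.
\begin{enumerate}
\item The norm $\Vert i_*[\Sigma] \Vert_{\Delta}$ is at most the supremum of $\langle \omega, \Sigma \rangle$ over closed invariant $k$--forms $\omega$ of size at most $k!$.
\item For $f \co M \rightarrow N$ as in Theorem~\ref{sharp-thm}, there is a closed invariant $k$--form $\omega$ of size at most $k^{k/2}/(k-1)^k$ with $\langle \omega, \Sigma \rangle = \deg(f \circ i) \cdot \Vol N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Gromov's duality principle and Mapping Theorem (\cite[Sections 1.1 and 3.1]{Gromov82}, or~\cite{Ivanov87}), the simplicial norm of a class in $H_k(M; \mathbb{R})$ is the supremum of its pairings with invariant alternating cocycles $c \co \Gamma^{k+1} \rightarrow [-1, 1]$. Extend such a cocycle multilinearly, and put
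\[\omega_{\mu}(u_1, \ldots, u_k) = k! \cdot c(\mu, u_1, \ldots, u_k).\]
Each $u_j$ has total mass $0$, so the cocycle identity shows that the right-hand side does not depend on $\mu$. Thus $\omega$ is closed. It has size at most $k!$ because $\Vert u_j \Vert_1 \leq \vert u_j \vert_{\mu}$. Its integral over the simplex with vertices $\gamma_0, \ldots, \gamma_k$ is $c(\gamma_0, \ldots, \gamma_k)$, so computing with a triangulation we see that $\langle \omega, \Sigma \rangle$ is the pairing of $c$ with $i_*[\Sigma]$. This proves the first statement.

For the second statement, $\Gamma$ acts on $\mathbb{H}^k$ through $f_*$. Suppose first that $k \geq 3$. Fix $o \in \mathbb{H}^k$, let $\nu_{\gamma}$ be the visual probability measure on $\partial \mathbb{H}^k$ seen from $\gamma o$, and define $\nu_{\mu}$ and $\nu_u$ by linearity. Let $b_{\zeta}$ be the Busemann function of $\zeta \in \partial\mathbb{H}^k$ that vanishes at $o$. The barycenter $y(\mu)$ is the point that minimizes the proper convex function $\int b_{\zeta}\, d\nu_{\mu}(\zeta)$. The Hessian of this function is $\mathrm{Id} - H$, where $\langle He, e \rangle = \int db_{\zeta}(e)^2\, d\nu_{\mu}$. The matrix $H$ is positive definite with trace $1$, so the Hessian is positive definite, and $y$ is smooth and equivariant. Let $\omega$ be the pullback by $y$ of the hyperbolic volume form. For an equivariant tame map $G$, the composition $y \circ G$ descends to a map $\Sigma \rightarrow N$ homotopic to $f \circ i$, so $\langle \omega, \Sigma \rangle$ has the stated value.

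Differentiating the equation $\int db_{\zeta}\, d\nu_{\mu} = 0$ and using Cauchy--Schwarz gives
\[\bigl\vert \langle (\mathrm{Id} - H)\, dy(u), e \rangle \bigr\vert = \Bigl\vert \int db_{\zeta}(e)\, d\nu_u \Bigr\vert \leq \vert u \vert_{\mu} \cdot \langle He, e \rangle^{1/2}\]
for all $e$. That is, $H^{-1/2}(\mathrm{Id} - H)\, dy(u)$ has length at most $\vert u \vert_{\mu}$. The bound on the size now follows from the inequality
\[\frac{(\det H)^{1/2}}{\det(\mathrm{Id} - H)} \leq \frac{k^{k/2}}{(k-1)^k},\]
which holds for every positive definite symmetric $k \times k$ matrix of trace $1$ when $k \geq 3$~\cite[Appendix B]{BCG95}.

For $k = 2$, fix $\zeta \in \partial \mathbb{H}^2$ and let $c(\gamma_0, \gamma_1, \gamma_2) \in \{0, \pm\pi\}$ be the signed area of the ideal triangle with vertices $\gamma_j\zeta$. This cocycle represents the pullback of the area class of $N$. We define $\omega = 2c$ as in the first part, and must show $\vert c(\mu, u_1, u_2) \vert \leq \vert u_1 \vert_{\mu} \vert u_2 \vert_{\mu}$. Push $\mu$, $u_1$, and $u_2$ forward to the circle by $\gamma \mapsto \gamma\zeta$, which does not increase the Fisher norms. By the cocycle identity we may replace the first argument of $c$ by a point of the circle that is not an atom of $\mu$. Starting from that point, list the atoms in order, and assign them consecutive subintervals of $[0,1]$ with lengths equal to their masses. Let $f_j$ be the step function whose integral over each subinterval is the mass that $u_j$ gives to the corresponding atom. Then $f_j$ has mean $0$ and $\Vert f_j \Vert_{L^2} \leq \vert u_j \vert_{\mu}$. If $F_1$ is a primitive of $f_1$, then
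\[c(\mu, u_1, u_2) = \pi \iint \operatorname{sign}(s' - s) f_1(s) f_2(s')\, ds\, ds' = 2\pi \int_0^1 F_1 f_2.\]
By Wirtinger's inequality the absolute value is at most $\Vert f_1 \Vert_{L^2} \Vert f_2 \Vert_{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main-thm} and~\ref{sharp-thm}]
Let $k = n-1$. We may assume that $M$ is oriented. Indeed, pulling $\Sigma$ back to the orientation double cover doubles its area and its degree, and at least doubles its simplicial norm.

Suppose that $V_0$ is large, and let $L = \log V_0$. Apply Lemma~\ref{stability-lemma} with $R = 1$ and $r = 1 - 1/L$, and let $\widehat{\Sigma}'$ be the preimage of $\Sigma'$ in $\widetilde{M}$. An intrinsic ball in $\widehat{\Sigma}'$ lies in a single component and in the ambient ball of the same radius, so $V_r(\widehat{\Sigma}') \leq 2LV_0$. After we multiply lengths by $1/r$, unit balls have area at most $L^2V_0$. Theorem~\ref{volume-thm}, with $V = L^2V_0$, shows that every closed invariant $k$--form of size at most $A$ satisfies
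\[\vert \langle \omega, \Sigma' \rangle \vert \leq A \cdot k^{-k/2} \cdot \bigl(L + \const(k) \cdot \log L\bigr)^k \cdot (\Area \Sigma + \delta),\]
where we have absorbed the factor $r^{-k}$ into the term $\const(k) \cdot \log L$. The simplicial norm and the degree are the same for $\Sigma'$ as for $\Sigma$. Using Lemma~\ref{forms-lemma} and letting $\delta \rightarrow 0$, we obtain the first inequality of Theorem~\ref{sharp-thm}, as well as
\[\Vert i_*[\Sigma] \Vert_{\Delta} \leq k! \cdot k^{-k/2} \cdot \bigl(L + \const(k) \cdot \log L\bigr)^k \cdot \Area \Sigma.\]
This proves Theorem~\ref{main-thm} for large $V_0$.

If $2^{k+2}V_0 < \varepsilon(k)$, apply Lemma~\ref{stability-lemma} with $R = 1$ and $r = \frac{1}{2}$ and then double all lengths. Unit balls in $\widehat{\Sigma}'$ now have area less than $\varepsilon(k)$, so Theorem~\ref{volume-thm} and Lemma~\ref{forms-lemma} give $\Vert i_*[\Sigma] \Vert_{\Delta} = 0$. The remaining values of $V_0$ lie between two positive constants depending on $n$. For these we replace $V_0$ by the larger constant and increase $\const(n)$.

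For the second inequality of Theorem~\ref{sharp-thm}, we use only the following consequence of the hypothesis:
\begin{equation}\label{product-eq}
V_R(\widetilde{M}) \leq 2R \cdot V_R(\mathbb{H}^k).
\end{equation}
We may assume that $R$ is large, since for bounded $R \geq 2$ a large constant makes the inequality trivial. The right-hand side of~\eqref{product-eq} is at most $\const(k) \cdot Re^{(k-1)R}$. So after we divide lengths by $R$, we may take $V_0 = e^{(k-1)R}$, and the first inequality gives
\[\vert \deg(f \circ i) \vert \cdot \Vol N \leq \bigl(R + \const(k) \cdot \log R\bigr)^k \cdot R^{-k} \cdot \Area \Sigma,\]
which implies the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{guth-thm}]
Passing to a double cover if necessary, assume that $N$ is oriented. If $V_R(\widetilde{N}, \widetilde{g}) \leq V_R(\mathbb{H}^k)$, then the Riemannian product $M = (N, g) \times S^1$ satisfies~\eqref{product-eq}. Applying the preceding argument to a slice and to the projection onto $N$, we contradict the hypothesis on $\Vol(N, g)$.
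\end{proof}

\section{Collapsing the thin part}\label{section-thin}

In this section we prove Theorem~\ref{volume-thm}, with
\[\varepsilon = \varepsilon(k) = \frac{V_1(\mathbb{R}^k)}{2(64k)^k}.\]
All balls are closed. The \textbf{\textit{thick part}} $T$ is the closed invariant set of points $x \in \widehat{\Sigma}$ with $\Vol B(x, 1) \geq \varepsilon$, and the \textbf{\textit{depth}} of a point is $D(x) = \dist(x, T) \in [0, \infty]$.

At points of moderate depth we can use a truncated version of the exponential kernel from~\cite{BCG95}. Choose a relatively compact Borel fundamental domain $\Phi \subset \widehat{\Sigma}$. Given $a, R > 0$, define
\[\varphi_x(y) = \max\bigl(e^{-a \cdot d(x, y)} - e^{-aR}, 0\bigr), \qquad S(x)(\gamma) = \frac{1}{\Vert \varphi_x \Vert^2}\int_{\gamma\Phi} \varphi_x^2,\]
where $\Vert \cdot \Vert$ is the $L^2$ norm on $\widehat{\Sigma}$. The map $S$ is equivariant and tame.

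\begin{lemma}\label{smoothing-lemma}
For all $a$ and $R$, the form $Q_S$ is bounded. Furthermore, suppose that $b \geq 1$, $R \geq \const(k, b)$, and $V_R(\widehat{\Sigma}) \leq e^R$. Then for a suitable $a$, on the set $\{D \leq b \log R\}$ we have
\[\sqrt{\tr Q_S} \leq 1 + \const(k, b) \cdot \frac{\log R}{R}.\]
\end{lemma}

\begin{proof}
Let $m_{\gamma}(x) = \int_{\gamma\Phi} \varphi_x^2$ and $m = \sum_{\gamma} m_{\gamma}$. We may differentiate under the integral, because $\varphi_x(y)$ is uniformly Lipschitz in $x$ and, at each $x$, is differentiable for almost every $y$. By Cauchy--Schwarz,
\[Q_S(e) = \frac{1}{m}\sum_{\gamma} \frac{dm_{\gamma}(e)^2}{m_{\gamma}} - \frac{dm(e)^2}{m^2} \leq \frac{4\Vert \partial_e \varphi_x \Vert^2}{\Vert \varphi_x \Vert^2}.\]
For almost every $y \in B(x, R)$, the gradient of $\varphi_x(y)$ in $x$ has length $a(\varphi_x(y) + e^{-aR})$, and outside this ball it is $0$. Summing over an orthonormal basis, we get
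\[\sqrt{\tr Q_S} \leq 2a\left(1 + \frac{e^{-aR} \cdot V_R(\widehat{\Sigma})^{1/2}}{\Vert \varphi_x \Vert}\right).\]
The right-hand side is bounded because $\Sigma$ is compact.

For the second statement take $a = \frac{1}{2} + (b+1)(\log R)/R$, which is at most $1$ for large $R$. The numerator above is then at most $R^{-b-1}$. If $D(x) \leq b\log R$, then $B(x, b \log R + 1)$ has volume at least $\varepsilon$, and on this ball $\varphi_x \geq e^{-1}R^{-b} - e^{-R/2} \geq \frac{1}{4}R^{-b}$. Thus the fraction is at most $4/(R\sqrt{\varepsilon})$.
\end{proof}

At great depth we have no uniform control over $S$, and we replace it by a map of rank less than $k$. The next lemma bounds the cost of the replacement. Let $w = k+3$.

\begin{lemma}[Collapsing lemma]\label{collapse-lemma}
There is a constant $C_0 = C_0(k) > 0$ with the following property. Let $t \geq 0$, and let $S$ be an equivariant tame map such that $Q_S$ is bounded and $\tr Q_S \leq 4$ on $\{D < t + w\}$. Then every closed invariant $k$--form $\omega$ of size at most $A$ satisfies
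\[\vert \langle \omega, \Sigma \rangle \vert \leq A \left(\int_{\{D \leq t\}} \Jac S + C_0 \cdot \Vol\{\vert D - t \vert < w\}\right),\]
where the integral and the volume are taken in $\Sigma$.
\end{lemma}

The proof uses a discrete version of Papasoglu's area-minimizing separating sets~\cite{Papasoglu20}, as developed in~\cite{Nabutovsky22, Alpert22}. We cut $k$ times, almost minimizing each time, and the points that lie on all $k$ cuts are forced into the thick part. Following Braun and Sauer~\cite{BraunSauer}, we use a measure-preserving action of $\Gamma$ in place of finite covers, so the cuts are random. Random partitions also appear in Zhang's proof~\cite{Zhang26}, where they are used to count the points lying on all the cuts. That count loses a dimensional factor on the whole manifold. We use the cuts only beyond depth $t$, so that the loss is confined to a layer.

\begin{proof}
Fix $\eta < 1/(100k)$ such that the injectivity radius of $\Sigma$ is greater than $10\eta$ and every ball of radius at most $10\eta$ has volume between half and twice the Euclidean volume. Let $X \subset \widehat{\Sigma}$ be the preimage of a maximal $\eta$--separated subset of $\Sigma$. The $\eta$--balls around the points of $X$ cover $\widehat{\Sigma}$, and the $\frac{\eta}{2}$--balls have disjoint interiors. Two points of $X$ are \textbf{\textit{neighbors}} if their distance is at most $4\eta$. Let $\delta > 0$. In this proof $C$ denotes constants depending only on $k$, while $K$ denotes constants that may depend on $\widehat{\Sigma}$, $S$, $X$, and $\eta$, but not on $\delta$ or on any random choice. Each point of $X$ has at most $C$ neighbors.

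\medskip
\emph{Step 1: the cuts.}
Let $\Omega$ be the product of countably many copies of the probability space $[0,1]^{\Gamma}$, on each of which $\Gamma$ acts by shifting coordinates. A \textbf{\textit{labeling}} is a measurable map $p \co \Omega \times X \rightarrow \Gamma$ that depends on only finitely many of the copies and satisfies $p(\gamma\xi, \gamma v) = \gamma p(\xi, v)$ almost surely. For example, we can label the points of $\gamma\Phi$ by $\gamma$. Given finitely many labelings, there is always an unused copy of $[0,1]^{\Gamma}$, which is independent of them. We usually omit $\xi$ from the notation.

Let $\partial p$ be the set of points of $X$ that have a neighbor with a different label. For an equivariant random subset $Z \subseteq X$, we define the \textbf{\textit{density}}
\[\dens Z = \sum_{v \in X/\Gamma} \Pr(v \in Z).\]
Put $Z_0 = X$. For $j = 1, \ldots, k$, select a labeling $p_j$ for which $\dens(Z_{j-1} \cap \partial p_j)$ is within $\delta$ of the infimum over all labelings, and put $Z_j = Z_{j-1} \cap \partial p_j$. We think of $Z_j$ as having codimension $j$.

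\medskip
\emph{Step 2: the last cut avoids the thin part.}
We claim that
\begin{equation}\label{thin-eq}
\Pr(v \in Z_k) \leq K\delta \qquad \text{for all } v \in X \setminus T.
\end{equation}
Fix $v \in X$. Let $B_l = X \cap B(v, 4\eta l)$ and $b_j(l) = \#(Z_j \cap B_l)$, and let $m = \lfloor 1/(16\eta) \rfloor$. For $1 \leq j \leq k$ and $0 \leq l \leq 2m-2$, consider the inequality
\begin{equation}\label{coarea-eq}
b_j(l) \leq b_{j-1}(l+2) - b_{j-1}(l),
\end{equation}
and let $E$ be the event that it fails. Suppose that we modify $p_j$ by giving all of $B_{l+1}$ the same label. Then no point of $B_l$ belongs to $\partial p_j$ any longer, and membership in $\partial p_j$ is unchanged outside $B_{l+2}$. So on the event $E$, the number of points of $Z_{j-1} \cap \partial p_j$ in $B_{l+2}$ decreases by at least $1$.

To make this modification equivariant, let $\Lambda$ be the finite set of $\lambda \in \Gamma$ such that $\lambda B(v, 1)$ meets $B(v, 1)$, and let $(\xi_{\gamma})$ be the coordinates on an unused copy of $[0,1]^{\Gamma}$. Call $\gamma$ active if $\xi_{\gamma} > \xi_{\gamma\lambda}$ for all $\lambda \in \Lambda \setminus \{1\}$. Each $\gamma$ is active with probability $1/\#\Lambda$, and the balls $\gamma B(v, 1)$ with $\gamma$ active are disjoint. For each active $\gamma$ such that the translated event $\gamma E$ occurs, give all of $\gamma B_{l+1}$ the label $\gamma$. These modifications do not interact, because $B_{l+3} \subset B(v, 1)$, and the result is a labeling. By equivariance, summing the expected effects of all $\gamma$ over a set of representatives for $X/\Gamma$ is the same as summing the expected effect of $\gamma = 1$ over all of $X$. Thus $\dens(Z_{j-1} \cap \partial p_j)$ decreases by at least $\Pr(E)/\#\Lambda$. By the choice of $p_j$ we have $\Pr(E) \leq \#\Lambda \cdot \delta$.

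Therefore, outside an event of probability at most $K\delta$, inequality~\eqref{coarea-eq} holds for all $j$ and $l$. If in addition $v \in Z_k$, then $b_k(l) \geq 1$ for all $l$, and Pascal's rule gives $b_{k-j}(2l) \geq \binom{l}{j}$ for $0 \leq l \leq m$ and $0 \leq j \leq k$. In particular, the number of points of $X$ in $B(v, \frac{1}{2})$ is at least
\[\binom{m}{k} \geq \left(\frac{m}{k}\right)^k \geq (32k\eta)^{-k}.\]
Adding the volumes of their $\frac{\eta}{2}$--balls gives $\Vol B(v, 1) \geq \varepsilon$, so $v \in T$. This proves~\eqref{thin-eq}.

\medskip
\emph{Step 3: the cuts are small near depth $t$.}
For $0 \leq j \leq k$, let $U_j$ be the set of $v \in X$ with $\vert D(v) - t \vert \leq k + 2 - j$. We claim that
\begin{equation}\label{layer-eq}
\dens(Z_j \cap U_j) \leq C\eta^{j-k} \cdot \Vol\{\vert D - t \vert < w\} + C\delta.
\end{equation}
For $j = 0$ this follows from the disjointness of the $\frac{\eta}{2}$--balls. So it suffices to show, for $j \geq 1$, that
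\begin{equation}\label{step-eq}
\dens(Z_j \cap U_j) \leq C\eta \cdot \dens(Z_{j-1} \cap U_{j-1}) + \delta.
\end{equation}

We build a competitor to $p_j$ by sampling from $S$, using the standard device of exponential clocks (see~\cite{BNS13}). From an unused copy of $[0,1]^{\Gamma}$ we get independent exponential variables $e_{\gamma} = -\log \xi_{\gamma}$. Let $q(v)$ be the element $\gamma$ in the support of $S(v)$ that minimizes $e_{\gamma}/S(v)(\gamma)$. This defines a labeling, and it satisfies
\[\Pr\bigl(q(v) \neq q(v')\bigr) \leq \Vert S(v) - S(v') \Vert_1.\]
To see this, let $\mu^-$ and $\mu^+$ be the pointwise minimum and maximum of $S(v)$ and $S(v')$, and let $d = \Vert S(v) - S(v') \Vert_1$. Both labels equal $\gamma$ if $e_{\gamma}/\mu^-(\gamma) < e_{\gamma'}/\mu^+(\gamma')$ for all $\gamma' \neq \gamma$, and this has probability at least $\mu^-(\gamma)/\Vert \mu^+ \Vert_1$. Summing over $\gamma$, the labels agree with probability at least $(1 - \frac{d}{2})/(1 + \frac{d}{2}) \geq 1 - d$.

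On the open set $\{D < t + w\}$ the map $S$ is locally $2$--Lipschitz in the $\ell^1$ norm. Thus $\Pr(v \in \partial q) \leq C\eta$ for $v \in U_0$, and this event is independent of $Z_{j-1}$.

Let $h = \vert D - t \vert - (k + 2 - j)$, viewed as a function on $X$, so that $U_j = \{h \leq 0\}$ and $U_{j-1} = \{h \leq 1\}$. The values of $h$ at neighbors differ by at most $4\eta$, or are both infinite. By averaging we can select $r \in (\frac{1}{4}, \frac{3}{4})$ with
\[\dens\bigl(Z_{j-1} \cap \{\vert h - r \vert \leq 4\eta\}\bigr) \leq 16\eta \cdot \dens(Z_{j-1} \cap U_{j-1}).\]
Let $p'$ be the labeling equal to $q$ on $\{h \leq r\}$ and to $p_j$ elsewhere. Then $\partial p'$ agrees with $\partial p_j$ on $\{h > r + 4\eta\}$ and with $\partial q$ on $\{h < r - 4\eta\}$. Because $p_j$ is minimizing up to $\delta$, we have
\begin{align*}
\dens\bigl(Z_j \cap \{h \leq r + 4\eta\}\bigr) &\leq \dens\bigl(Z_{j-1} \cap \partial p' \cap \{h \leq r + 4\eta\}\bigr) + \delta\\
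&\leq C\eta \cdot \dens(Z_{j-1} \cap U_{j-1}) + \delta,
\end{align*}
which gives~\eqref{step-eq}.

\medskip
\emph{Step 4: the random map.}
For $j = 1, \ldots, k$, define a $(1/\eta)$--Lipschitz function on $\widehat{\Sigma}$ by
\[\theta_j(x) = \min\Bigl(1, \max\bigl(0,\ 2 - \eta^{-1}\dist(x, X \setminus \partial p_j)\bigr)\Bigr).\]
If $\theta_j(x) > 0$, there are points of $X \setminus \partial p_j$ at distance less than $2\eta$ from $x$. Any two of them are neighbors, so they all have the same label, which we denote by $P_j(x)$ and regard as a vertex of $\Delta(\Gamma)$. The map $P_j$ is locally constant on $\{\theta_j > 0\}$, so the expression $\sin^2(\pi\theta_j/2) \cdot P_j$, extended by zero, is locally Lipschitz. Let $\chi = \min(1, \max(0, t + 1 - D))$, and define
\[F_{k+1} = S, \qquad F_j = \mix_{\theta_j}(P_j, F_{j+1}), \qquad G = \mix_{\chi}(S, F_1).\]
For each $\xi$ the map $G$ is tame, near each point it is determined by finitely many labels, and it satisfies $G(\gamma\xi, \gamma x) = \gamma G(\xi, x)$.

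Let $v \in X$, and let $j$ be the greatest index with $v \in Z_j$. If $j < k$, then $v \notin \partial p_{j+1}$, so on $B(v, \eta)$ we have $\theta_{j+1} = 1$ and $F_{j+1}$ is constant. Applying~\eqref{mix-eq} repeatedly, on $B(v, \eta)$ we get
\begin{equation}\label{rank-eq}
Q_{F_1} \leq \pi^2(d\theta_1^2 + \cdots + d\theta_j^2) \qquad \text{if } j < k,
\end{equation}
and for every value of $j$ we get
\begin{equation}\label{QG-eq}
Q_G \leq \pi^2 d\chi^2 + Q_S + \pi^2(d\theta_1^2 + \cdots + d\theta_j^2).
\end{equation}
In particular $Q_G$ is bounded by $K$.

By~\eqref{homotopy-eq} we have $G^*\omega - S^*\omega = d\beta$ for each $\xi$, and by~\eqref{mix-eq} the form $\beta$ is bounded by $AK$. We may therefore take expectations, to get $\mathbb{E}[G^*\omega] - S^*\omega = d\,\mathbb{E}[\beta]$. All forms in this equation are invariant, so integrating over $\Sigma$ gives
\[\vert \langle \omega, \Sigma \rangle \vert = \Bigl\vert \int_{\Sigma} \mathbb{E}[G^*\omega] \Bigr\vert \leq A \int_{\Sigma} \mathbb{E}[\Jac G].\]

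We split the last integral into three parts. On $\{D \leq t\}$ we have $G = S$, so this part contributes $\int_{\{D \leq t\}} \Jac S$.

On $\{D > t + 1\}$ we have $G = F_1$, and each ball $B(v, \eta)$ that meets this set has $v \notin T$. By~\eqref{rank-eq}, the Jacobian of $F_1$ vanishes on the ball unless $v \in Z_k$. By~\eqref{thin-eq}, this part contributes at most $K\delta$.

Finally, each ball $B(v, \eta)$ that meets $\{t < D \leq t + 1\}$ has $v \in U_k \subseteq U_j$, where $j$ is as above. On this ball, \eqref{QG-eq} shows that $Q_G$ is at most $C\eta^{-2}$ on all unit vectors, and at most $C$ on the unit vectors in the common kernel of $d\theta_1, \ldots, d\theta_j$. That kernel has dimension at least $k - j$, so Hadamard's inequality gives $\Jac G \leq C\eta^{-j}$. By~\eqref{layer-eq}, this part contributes at most
\[\sum_{j = 0}^k C\eta^{k-j} \cdot \dens(Z_j \cap U_j) \leq C \cdot \Vol\{\vert D - t \vert < w\} + C\delta.\]
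Adding the three parts and letting $\delta \rightarrow 0$ proves the lemma.
\end{proof}

It remains to choose the depth $t$. Either some layer is small enough to be paid for by the volume that we discard behind it, or the volume decays exponentially with depth.

\begin{proof}[Proof of Theorem~\ref{volume-thm}]
If $V < \varepsilon$, then $T$ is empty and $D$ is infinite everywhere. Lemma~\ref{collapse-lemma}, applied to any of the maps $S$ from Lemma~\ref{smoothing-lemma}, gives $\langle \omega, \Sigma \rangle = 0$.

For the second statement, let $\kappa = k^{-k/2}$. We first show that if $R \geq \const(k)$ and $V_R(\widehat{\Sigma}) \leq e^R$, then
\begin{equation}\label{normalized-eq}
\vert \langle \omega, \Sigma \rangle \vert \leq A\kappa\left(1 + \const(k) \cdot \frac{\log R}{R}\right)\Vol \Sigma.
\end{equation}
Let $m_l = \Vol\{D > 2lw\}$, measured in $\Sigma$. Let $\lambda = C_0/(C_0 + \kappa) < 1$, and let $l_0$ be the least integer with $\lambda^{l_0} \leq 1/R$. If some $l$ with $0 \leq l < l_0$ satisfies $m_{l+1} \geq \lambda m_l$, then for that $l$ we have $C_0(m_l - m_{l+1}) \leq \kappa m_{l+1}$. Otherwise $m_{l_0} \leq (\Vol \Sigma)/R$, and we take $l = l_0$. In both cases, $t = (2l+1)w$ satisfies
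\begin{equation}\label{choice-eq}
C_0 \cdot \Vol\{\vert D - t \vert < w\} \leq \kappa \cdot \Vol\{D > t\} + \frac{C_0}{R} \cdot \Vol \Sigma.
\end{equation}

We have $t + w \leq 2(l_0 + 1)w \leq b \log R$, where $b$ depends only on $k$. Take $S$ from Lemma~\ref{smoothing-lemma} with this value of $b$. For large $R$ it satisfies $\tr Q_S \leq 4$ on $\{D < t + w\}$, and on the same set the inequality of arithmetic and geometric means gives
\[\Jac S \leq \left(\frac{\tr Q_S}{k}\right)^{k/2} \leq \kappa\left(1 + \const(k) \cdot \frac{\log R}{R}\right).\]
Substituting this bound and~\eqref{choice-eq} into Lemma~\ref{collapse-lemma} gives~\eqref{normalized-eq}.

Now suppose that $V_1(\widehat{\Sigma}) \leq V$ with $V$ large. Let $R = \log V + 2k\log\log V$, so that $R^kV \leq e^R$. After we multiply lengths by $R$, inequality~\eqref{normalized-eq} applies. In terms of the original metric, it implies
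\[\vert \langle \omega, \Sigma \rangle \vert \leq A\kappa\bigl(R + \const(k) \cdot \log R\bigr)^k \Vol \Sigma,\]
and the theorem follows.
\end{proof}

\section{Examples}\label{section-examples}

Throughout this section $N$ is a closed connected oriented hyperbolic manifold of dimension $k = n - 1 \geq 2$. A slice of $N \times S^1$ is a retract, so the simplicial norm of its class is the simplicial volume of $N$, which is a positive dimensional constant times $\Vol N$~\cite{Gromov82}. Product metrics already show that we cannot lower the exponent in Theorem~\ref{main-thm} or the leading constant in Theorem~\ref{sharp-thm}.

\begin{proposition}\label{product-prop}
For all $V_0 \geq \const(n)$, there is a metric on $M = N \times S^1$ with $V_1(\widetilde{M}) \leq V_0$ and a slice $\Sigma$ such that
\[\Vol N = \left(\frac{\log V_0}{n-2}\right)^{n-1} \cdot \Area \Sigma.\]
\end{proposition}

\begin{proof}
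Let $R = (\log V_0)/(k-1)$, divide lengths in $N$ by $R$, and take the product with a circle. Each slice has area $R^{-k}\Vol N$. Unit balls in the universal cover have volume at most $2R^{-k}V_R(\mathbb{H}^k)$, which is less than $e^{(k-1)R} = V_0$ when $R$ is large.
\end{proof}

If we use a very small $2$--sphere in place of the circle, then the slices keep the same area while the unit balls have arbitrarily small volume. So Theorem~\ref{main-thm} has no analogue for arbitrary classes of codimension $2$.

The error term in Theorem~\ref{sharp-thm} may look like an artifact of the choice of depth in Section~\ref{section-thin}, but it has the correct order. A ball of radius $R$ in $\mathbb{H}^k \times \mathbb{R}$ extends about $\sqrt{R}$ in the vertical direction before its horizontal slices become much smaller. Warping the metric removes this factor from the volume, and the savings allow us to shrink the whole manifold.

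\begin{proposition}\label{error-prop}
For all $R \geq \const(n)$, there is a metric on $M = N \times S^1$ with $V_R(\widetilde{M}) \leq V_R(\mathbb{H}^{n-1} \times \mathbb{R})$ and a slice $\Sigma$ such that
\[\Area \Sigma \leq \left(1 - \frac{\log R}{8(n-2)R}\right) \cdot \Vol N.\]
\end{proposition}

\begin{proof}
Start with the metric $\phi(t)^2 \cdot \mathrm{hyp} + dt^2$ on $N \times \mathbb{R}/2\pi\mathbb{Z}$, where $\phi(t) = 2 - \cos t$. The slice $t = 0$ has area $\Vol N$. Let $\psi(t) = \int_0^t \sqrt{1 - \phi^{-2}}$. If a path in the universal cover has hyperbolic speed $\sigma$ and vertical speed $\tau$, then by Cauchy--Schwarz we have $\sigma + \psi'\tau \leq \sqrt{\phi^2\sigma^2 + \tau^2}$. Thus
\[d\bigl((x, t), (x', t')\bigr) \geq d_{\mathbb{H}^k}(x, x') + \vert \psi(t) - \psi(t') \vert.\]
The function $\psi$ is within a bounded distance of a linear function with positive slope. So for every $\rho$, the ball of radius $\rho$ around $(x, t)$ has volume at most
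\[\const(k) \cdot \int_{\mathbb{R}} e^{(k-1)(\rho - \vert \psi(t) - \psi(t') \vert)}\, dt' \leq \const(k) \cdot e^{(k-1)\rho}.\]

Now divide all lengths by $1 + s$, where $s = (\log R)/(4(k-1)R)$. Balls of radius $R$ in the new metric have volume at most $\const(k) \cdot R^{1/4}e^{(k-1)R}$. On the other hand, a ball of radius $R$ in $\mathbb{H}^k \times \mathbb{R}$ contains the product of a ball of radius $R - 1$ with an interval of length $2\sqrt{R}$, so its volume is at least a positive constant times $R^{1/2}e^{(k-1)R}$. For large $R$ this proves the comparison of volumes. The slice $t = 0$ now has area $(1+s)^{-k}\Vol N \leq (1 - \frac{s}{2})\Vol N$.
\end{proof}

\end{document}
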